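\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calU}{\mathcal U}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\barg}{\bar g}
\newcommand{\hg}{\hat\gamma}
\newcommand{\be}{\mathbf e}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
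\newcommand{\inj}{\operatorname{inj}}

\title{Einstein manifolds with bounded Weyl energy:\\ sharp boundary regularity and bubbling.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the Weyl energy $\int |W|^2$ of a Poincar\'e--Einstein four-manifold controls its conformal infinity. A complete Einstein metric which is convex at infinity has finite energy if and only if it has a conformal infinity of class $\calC^0\cap H^{3/2}$, and the analogous statement holds in all higher dimensions. We also prove a compactness theorem for noncollapsed sequences with bounded energy, with Euler characteristic and Yamabe constant bounded below, and with no regularity bound on the conformal infinities. The compactified metrics converge weakly in $H^2$ away from finitely many points. Outside those points, uniform convergence fails exactly where an Einstein bubble escapes to infinity.
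\end{abstract}

\section{Introduction}
Let $(M^4,g)$ be Poincar\'e--Einstein, so that $\Ric=-3g$ and a conformal multiple of $g$ extends to a compact manifold with boundary. Anderson \cite{An3} proved that its renormalized volume $V$ satisfies
\begin{equation}\label{anderson}
8\pi^2\chi(M)=\frac14\int_M|W|^2\,d\mu+6V .
\end{equation}
Once the topology is fixed, $V$ therefore carries the same information as the Weyl energy $\calE(g)=\int|W|^2\,d\mu$. The renormalized area of a minimal surface in $\HH^3$ is related in the same way to its total curvature.

Alexakis and Mazzeo \cite{AM} studied how the energy of a Willmore surface in $\HH^3$ controls its boundary curve. They showed that a logarithmically weighted energy gives $\calC^1$ control, that bounded sequences converge away from finitely many points, and that a loss of $\calC^1$ convergence in the small energy regions is caused by bubbles escaping to infinity. They also posed the intrinsic problem: given Poincar\'e--Einstein four-manifolds with $\calE(g_j)\le C$, how does this bound, or a weighted version of it, control the regularity of their conformal infinities? This is the problem we address. For minimal surfaces, the regularity corresponding to the unweighted energy was later identified by Bishop \cite{Bi}. It is that of the Weil--Petersson curves, whose arclength parametrizations lie in $H^{3/2}$.

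There are two bodies of earlier work on the Einstein side. The first concerns compactness; see \cite{An4,CGQ,CG} and the recent papers \cite{Lo,MWYZ}. There the boundary metrics are assumed to lie in a compact subset of some $\calC^{k,\alpha}$, and one controls the interior. Our problem runs in the opposite direction. The second concerns the construction of a conformal boundary from the behaviour of the curvature. Bahuaud and Gicquaud \cite{BG} and Hu, Qing and Shi \cite{HQS} do this when the curvature tends to $-1$ exponentially fast. Gicquaud, Ji and Shi \cite{GJS} deduce such decay in dimension $n+1\ge7$ from $W\in L^q$ with $q<n/2$. The Sobolev theory of Allen, Lee and Maxwell \cite{ALM} requires a H\"older continuous conformal infinity. The conformally invariant energy lies outside all of these results, because it is unchanged when a feature of the boundary is shrunk to a point.

\medskip
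{\bf Results:} We first show that finite energy is equivalent to the conformal infinity being of class $\calC^0\cap H^{3/2}$. This is the Einstein counterpart of Bishop's theorem, with one difference. The space $H^{3/2}(\RR^3)$ contains unbounded functions, just as a Weil--Petersson curve may spiral and fail to be $\calC^1$. Nevertheless, the smooth structure at infinity can always be chosen so that the boundary metric is continuous. No weight is needed. When the energy is small, the estimate is linear in $\sqrt{\calE}$.

We then treat sequences with bounded energy. Here we assume neither convexity nor a sign for the curvature, and the topology may change in the limit. We prove convergence to an Einstein orbifold whose conformal infinity is again of class $\calC^0\cap H^{3/2}$, and we show that bubbling is the only cause of nonuniform convergence outside a finite set.

\medskip
{\bf Outline:} In \S2 we use the Riccati equation to describe an end of finite energy as a slowly varying family of metrics $\gamma_r$ on a fixed manifold. The rate of change is square integrable over all locations and scales. It need not be integrable in $r$, so $\gamma_r$ need not converge.

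\medskip
\noindent{\it Regularity:} The main step is in \S3. At a single point, any change in a metric can be undone by a diffeomorphism. At each scale we do this on a net of points, chosen to follow the concentration of the energy at all finer scales. Along any trajectory, either the correction is very effective or the remaining energy drops by half, and the total change is then summable. The existence of bounded representatives modulo gauge in a critical Sobolev space was discovered, for linear equations, by Bourgain and Brezis \cite{BB}. Our halving argument is a metric version of the heavy path decomposition of a tree \cite{ST}.

The converse is proved in \S4. We show that the Gram matrix of $n$ harmonic functions, normalized to have determinant one, is harmonic up to quadratic errors, and that it determines the rest of the metric through ordinary differential equations.

\medskip
\noindent{\it Bubbling:} In \S5 we replace the distance function by the logarithm of the Yamabe defining function. We show that it behaves like a Busemann function, with an error bounded in $L^2$. The construction of \S3 then applies away from boundedly many unit balls. Examples are given in \S6.

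\medskip
{\bf Further questions:} We do not treat collapsing sequences, and we do not describe the limits obtained by rescaling at the finite exceptional set. We prove an inequality, rather than an identity, for the energies of the bubbles. The Bach-flat case, also raised in \cite{AM}, is not treated, though Proposition \ref{gauge} makes no use of the Einstein equation.

\subsection{Notation and terminology}
Throughout, $\dim M=n+1$ with $n\ge3$, and Einstein means $\Ric=-ng$. We set
\[
p=\frac{n+1}2,\qquad \calE(g)=\int_M|W|^p\,d\mu,\qquad \calX=\calC^0\cap W^{2-1/p,\,p}.
\]
The energy $\calE$ is conformally invariant, and $\calX$ is a space of tensors on $n$-manifolds. Note that $2-1/p=n/p$. If $n=3$, then $p=2$ and $\calX=\calC^0\cap H^{3/2}$.

A {\it compactification} of $(M,g)$ is a smooth compact manifold $\overline M$ with interior $M$ such that, for a smooth defining function $x$, the metric $x^2g$ extends to a continuous positive definite metric on $\overline M$. The smooth structure at the boundary is part of the data. The induced conformal class on $\del M$ is the {\it conformal infinity}.

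We say that $g$ is {\it convex at infinity} if the complement of some compact set has the form $\Sigma\times(0,\infty)$, with $\Sigma$ closed, $g=dr^2+g_r$ and $\del_rg_r>0$. This is implied by the existence of an essential set in the sense of \cite{GJS}. Some such condition is needed to exclude hyperbolic manifolds with cusps or with infinite topology.

For a smoothly compactified Einstein four-manifold, let $\calY(g)$ be the infimum of $(\int R+2\oint H)/\mathrm{Vol}^{1/2}$ over the smooth metrics on $\overline M$ conformal to $g$. By Escobar \cite{Es}, $\calY(g)$ is at most the value for the hemisphere, and it is attained by a metric $\barg=\rho^2g$ with constant scalar curvature and minimal boundary. The boundary is umbilic, hence totally geodesic. We call $\barg$ a {\it Yamabe compactification}.

\subsection{Results}
\begin{theorem}\label{main}
For a complete, connected, noncompact Einstein manifold $(M^{n+1},g)$ the following are equivalent:
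\begin{enumerate}
\item[a)] $g$ is convex at infinity and $\calE(g)<\infty$;
\item[b)] there is a compactification for which $x^2g\in\calC^0\cap W^{2,p}(\overline M)$;
\item[c)] there is a compactification whose conformal infinity contains a metric of class $\calX$.
\end{enumerate}
\end{theorem}

The implication b)$\Rightarrow$c) is the trace theorem. The next result is the quantitative version for small energy. It also shows that every small perturbation of class $\calX$ occurs.

\begin{theorem}\label{small}
Let $\gamma_S$ be the round metric on $S^n$. There are constants $\e_0,C>0$, depending only on $n$, with the following properties.
\begin{enumerate}
\item[a)] If $g$ is complete, Einstein, simply connected and nonpositively curved, and $\calE(g)\le\e_0$, then $g$ has a conformal infinity $[\gamma]$ on $S^n$ with $\|\gamma-\gamma_S\|_{\calX}\le C\calE(g)^{1/p}$.
\item[b)] If $\|\gamma-\gamma_S\|_{\calX}\le\e_0$, then $[\gamma]$ is the conformal infinity of a negatively curved Einstein metric on the ball with $\calE(g)^{1/p}\le C\|\gamma-\gamma_S\|_{\calX}$.
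\end{enumerate}
\end{theorem}

We now turn to sequences with bounded energy.

\begin{theorem}\label{compact}
Let $(M_j,g_j)$ be connected, smoothly compactified Einstein four-manifolds with
\begin{equation}\label{class}
\calE(g_j)\le\Lambda,\quad \chi(M_j)\ge-\Lambda,\quad \calY(g_j)\ge-\Lambda,\quad \inf_{q\in M_j}\mathrm{Vol}\,B(q,1)\ge\Lambda^{-1}.
\end{equation}
Let $\barg_j=\rho_j^2g_j$ be Yamabe compactifications, scaled so that $\max\rho_j=1$. After passing to a subsequence, there is a complete, possibly disconnected, Einstein orbifold $(M_\infty,g_\infty)$, with a compactified metric $\barg_\infty$ of class $\calC^0\cap H^2$ near its boundary $\Sigma$. There is also a finite set $\calF\subset\overline M_\infty$, consisting of the orbifold points and some points of $\Sigma$, such that the following hold.
\begin{enumerate}
\item[a)] There are embeddings $\iota_j$ into $\overline M_j$, defined for large $j$ on any given compact domain $\Omega\subset\overline M_\infty\setminus\calF$, which are smooth in the interior and carry boundary to boundary. On $\Omega$, the metrics $\iota_j^*\barg_j$ are continuous and uniformly equivalent to $\barg_\infty$. They converge to $\barg_\infty$ smoothly in the interior and weakly in $H^2$. In particular the boundary metrics are locally bounded in $\calC^0\cap H^{3/2}$ on $\Sigma\setminus\calF$, and converge weakly in $H^{3/2}_{\rm loc}$ there.
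\item[b)] For every $\delta>0$ one can choose $\Omega$ so that, for large $j$, $\overline M_j\setminus\iota_j(\Omega)$ is covered by balls of $\barg_j$-radius $\delta$ whose number is bounded independently of $\delta$ and $j$.
\item[c)] There is a countable set $\calB\subset\Sigma\setminus\calF$ such that a point $z\in\Sigma\setminus\calF$ lies outside $\calB$ if and only if $\iota_j^*\barg_j(q_j)\to\barg_\infty(z)$ for every sequence $q_j\to z$. For each $z\in\calB$ there are points $q_j\to z$ such that a subsequence of $(M_j,g_j,\iota_j(q_j))$ converges to a complete, simply connected, negatively curved Einstein manifold $(M_z,g_z)$ with $\calE(g_z)>0$. Moreover
\[
\calE(g_\infty)+\sum_{z\in\calB}\calE(g_z)\le\liminf_j\calE(g_j).
\]
\end{enumerate}
\end{theorem}

If the conformal infinity has Yamabe constant $Y>0$, then $\calY(g)>0$ by \cite{Qi}. In that case every ball has at least $(Y/Y(S^3))^{3/2}$ times the hyperbolic volume, by \cite{LQS}. Together with \eqref{anderson}, this gives the

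\begin{corollary}
Theorem \ref{compact} applies to any sequence of Poincar\'e--Einstein metrics on a fixed four-manifold whose renormalized volumes are bounded below and whose conformal infinities have Yamabe constants bounded below by a positive number.
\end{corollary}

\section{Some geometric lemmas}
This section converts an energy bound into estimates for the level sets of a distance function. The arguments are close to those in \cite{BG,GJS}. Where an Einstein metric has bounded curvature and injectivity radius bounded below, it has $\calC^k$ bounds of all orders in harmonic coordinates. We call this {\it bounded geometry}. The equation $\Delta W=\Rm*W$ then gives
\begin{equation}\label{interior}
|\nabla^kW|(q)\le C_k\|W\|_{L^p(B(q,1))}.
\end{equation}

\begin{lemma}\label{bddgeom}
If $g$ is Einstein, convex at infinity and of finite energy, then it has bounded geometry.
\end{lemma}
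\begin{proof}
Let $\kappa\ge4$ be so large that $\inj\ge1/\kappa$ on $\{1\le r\le2\}$. We claim that if the sectional curvatures are bounded by $\kappa^2$ on $\{\frac12\le r\le R+1/\kappa\}$, then $\inj>1/(2\kappa)$ on $\{1\le r\le R\}$. Otherwise take a point $q$ where this fails, with $r(q)$ minimal. Then $r(q)>2$, and there is a geodesic loop at $q$ of length at most $1/\kappa$. The function $r$ is convex and nonconstant on this loop, so it is smaller at the midpoint. But the injectivity radius at the midpoint is also at most $1/(2\kappa)$. This proves the claim.

Suppose the curvature is unbounded. Let $q_i$ maximize $|\Rm|\min(1,i-r)^2$ on $\{\frac12\le r\le i\}$, and put $\kappa_i^2=|\Rm|(q_i)$ and $s_i=\min(1,i-r(q_i))$. Then $\kappa_is_i\to\infty$ and $r(q_i)\to\infty$, and $|\Rm|\le4\kappa_i^2$ on $\{\frac12\le r\le r(q_i)+s_i/2\}$. By the claim, $(M,\kappa_i^2g,q_i)$ subconverges smoothly to a Ricci-flat manifold which is not flat. This is impossible, since the energy is scale invariant and the energy in $B(q_i,1)$ tends to zero.
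\end{proof}

Let $S=\nabla^2r\ge0$, and set $T=S-\coth r\,(g-dr^2)$.

\begin{lemma}\label{riccati}
Under the same hypotheses, every $\nabla^kT$ tends to zero at infinity. If $r_0\ge1$ and $|T|\le1/(10n)$ on $\{r\ge r_0\}$, then on this set
\[
\|\nabla^kT\|_{L^p\cap L^\infty}\le C_k\Big(\calE(g)^{1/p}+\sum_{i\le k}\|\nabla^iT\|_{L^p\cap L^\infty(\{r=r_0\})}\Big).
\]
The constant depends on the bounds for the geometry and on a bound for the sum on the right.
\end{lemma}
\begin{proof}
With $\lambda=\coth r$, the Riccati equation reads
\[
\nabla_rT+2\lambda T+T^2=-W(\cdot,\del_r)\del_r .
\]
Since $2\lambda T+T^2=(S+\lambda)T$ and $S\ge0$, we have
\begin{equation}\label{Tode}
\del_r|T|\le-|T|+C|W|.
\end{equation}
By \eqref{interior}, $W\to0$ at infinity, so $T\to0$ too.

Now differentiate $k$ times. Commuting $\nabla_r$ with $\nabla^k$ produces the operator $-S$ acting on each derivative slot, which has a favourable sign, together with terms of lower order. By induction on $k$ the coefficients of those terms are bounded, and
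\[
\del_r|\nabla^kT|\le-(2\lambda-2|T|)|\nabla^kT|+C_k\Big(\sum_{i<k}|\nabla^iT|+\sum_{i\le k}|\nabla^iW|\Big).
\]
This gives the decay and the $L^\infty$ bound. The logarithmic derivative of the area element of the level sets is $n\lambda+\tr T$, and $2p-n=1$. Thus $I(r)=\int_{\Sigma\times\{r\}}|\nabla^kT|^p$ satisfies $I'\le-\frac12I+C\int_{\Sigma\times\{r\}}(\cdots)^p$, where the dots stand for the last bracket above. Integrate in $r$, and use \eqref{interior} and induction.
\end{proof}

We also need a simple blow-up statement.

\begin{lemma}\label{blowup}
Let $g_j$ be Einstein metrics on a half-ball in $\{(x,y):x>0,\ y\in\RR^n\}$, centered at $z$. Suppose that $x^2g_j(q_j)$ tends to a fixed positive definite matrix $\barg(z)$ whenever $q_j\to z$. Given $(x_j,y_j)\to z$, pull back $g_j$ by $(x,y)\mapsto(x_jx,y_j+x_jy)$. After composing with diffeomorphisms which tend locally uniformly to the identity, these metrics converge smoothly to $x^{-2}\barg(z)$. The limit has constant curvature $-1$, and $|W_j|(x_j,y_j)\to0$.
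\end{lemma}
\begin{proof}
The rescaled metrics converge locally uniformly to $x^{-2}\barg(z)$, which has constant curvature $-|dx|^2_{\barg(z)}$. Small balls therefore have almost Euclidean volume, which for Einstein metrics implies bounded geometry \cite[\S3]{An2}. So the convergence is smooth up to diffeomorphisms. These converge to an isometry of the limit, which we may take to be the identity. The limit is Einstein, so its curvature is $-1$.
\end{proof}

\section{The key estimate: finite energy controls boundary regularity}
We now construct the coordinates at infinity. For use in \S5, we allow the metrics to be defined only over a neighbourhood of a compact set $K\subset\Sigma$. For Theorem \ref{main} one can take $K=\calU_r=\Sigma$.

\subsection{Slowly varying families of metrics}
Let $\Sigma$ be a closed $n$-manifold and let $\calU_r$, $r\ge0$, be a decreasing family of open sets, with $\calU_0=\Sigma$, all containing a compact set $K$. Let $\gamma_r$ be a metric and $\nu(\cdot,r)$ a function on $\calU_r$, both smooth in $(y,r)$. Define
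\[
h_r=e^{2r}\gamma_r,\qquad \del_r\gamma_r=2\gamma_r(T\cdot,\cdot),\qquad \tau=\sum_{i+j\le8}|\nabla^i\del_r^j(T,\nu)|,
\]
where norms and covariant derivatives refer to $h_r$. For an integer $k$, let $d_k$ be the length distance of $(\calU_k,h_k)$, with balls $B_k(y,s)$. We assume:
\begin{enumerate}
\item[(H1)] For each $k$, the set $\{d_k(\cdot,K)<10\}$ has compact closure in $\calU_{k+1}$. On it, $h_k$ has injectivity radius at least $i_0$, and its curvature and the first eight derivatives of its curvature are bounded by $1/i_0$.
\item[(H2)] $\tau\le\eta$ everywhere, and $\delta:=(\iint\tau^p\,d\mu_{h_r}dr)^{1/p}\le\Lambda$.
\end{enumerate}
For small $\eta$ we have $h_{k+1}\ge4h_k$, so $d_{k+1}\ge2d_k$.

Let $K_k=\{d_k(\cdot,K)\le1\}$. For $y\in K_k$, let $\e_k(y)$ be the supremum over $B_k(y,1)\times[k,k+1]$ of the derivatives of $(T,\nu)$ of order at most four. By the Sobolev inequality,
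\begin{equation}\label{sob}
\e_k(y)^p\le C\iint_{B_k(y,2)\times[k,k+1]}\tau^p .
\end{equation}
In particular $\e_k\le C\delta$, and $\sup\e_k\to0$ as $k\to\infty$.

Put $x=e^{-r}$. Given a family of diffeomorphisms $\Psi_r$ of $\Sigma$, generated by vector fields $Y_r$, we write
\[
F(y,r)=(\Psi_r(y),r),\qquad \hg_r=\Psi_r^*\gamma_r,\qquad\hat\nu=\nu\circ F,\qquad B=-x^{-1}\Psi_r^*Y_r .
\]
Then, for any function $f(r)$,
\begin{equation}\label{pullback}
F^*\big((1+\nu)^2dr^2+f^2\gamma_r\big)=(1+\hat\nu)^2dr^2+f^2\,\hg_r(dy+B\,dx,\,dy+B\,dx).
\end{equation}
Finally, write $y_k=\Psi_k(y)$, and set
\[
\calD=\{(y,r):y_{\lfloor r\rfloor}\in K_{\lfloor r\rfloor}\},\qquad \e(y,r)=\e_{\lfloor r\rfloor}(y_{\lfloor r\rfloor}).
\]

\begin{proposition}\label{gauge}
If $\eta\le\eta(n,i_0)$, there is a smooth family $\Psi_r$, equal to the identity for $r$ near $0$, with the following properties. The constant $C$ depends only on $n,i_0,\Lambda$.
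\begin{enumerate}
\item[a)] If $y_k\in\calU_k$, then $d_k(y_k,\Psi_r(y))\le\frac12$ for all $r\ge k$. If $(y,r')\in\calD$ and $r\le r'$, then $(y,r)\in\calD$.
\item[b)] On $\calD$ we have $|B|+|\hat\nu|\le C\e$. If $(y,r')\in\calD$ and $r\le r'$, then at $y$
\begin{equation}\label{osc}
e^{-\omega}\hg_r\le\hg_{r'}\le e^{\omega}\hg_r,\qquad \omega=C\Big(\delta\sup_{r\le s\le r'}\e(y,s)\Big)^{1/2}.
\end{equation}
\item[c)] Let $\del$ denote the covariant derivative of $dx^2+\gamma_0$. With respect to this metric, $w=(\hg-\gamma_0,B,\hat\nu)$ satisfies
\[
\|w\|_{L^\infty(\calD)}+\|\del w\|_{L^{2p}(\calD)}+\|\del^2w\|_{L^p(\calD)}\le C\delta .
\]
\end{enumerate}
\end{proposition}

We may assume that $\delta>0$. The proof occupies the next three subsections.

\subsection{Nets which follow the energy}
Let $\mu_k$ be the pushforward to $\Sigma$ of the measure $\tau^p\,d\mu_{h_r}dr$ on $\{r\ge k\}$, plus $2^{-k}\delta^p$ times a fixed smooth positive probability measure. For $z\in K$ put
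\[
m_k(z)=\mu_k(B_k(z,4))\quad(k\ge0),\qquad m_{-1}(z)=\mu_0(\Sigma)\le2\delta^p .
\]
These numbers decrease in $k$ and tend to zero uniformly on $K$. For each $k$ they have a positive lower bound. By \eqref{sob},
\begin{equation}\label{epsm}
\e_k(y)^p\le Cm_k(z)\qquad\text{if }d_k(y,z)\le1 .
\end{equation}
Let $i_k(z)$ be the least $i\ge0$ such that $m_{k+i}(z)\le\frac12m_{k-1}(z)$. For fixed $k$ it is bounded on $K$. It is large when the energy near $z$ at scale $k$ is concentrated very close to $z$.

Choose points of $K$ one after another. Each is to be at $d_k$-distance more than $2$ from the earlier ones, and subject to this, it is to have $i_k$ as large as possible. The process ends with a finite set $\calN_k$. Let $D_k(y)=\min(1,d_k(y,\calN_k))$.

\begin{lemma}\label{net}
For all $z\in K$ we have $D_k(z)\le2^{4-i_k(z)}$.
\end{lemma}
\begin{proof}
Suppose $i=i_k(z)\ge1$. Let $z'$ be the first chosen point with $d_k(z,z')\le2$. Then $i'=i_k(z')\ge i$. The balls $B_{k+i-1}(z,4)$ and $B_{k+i'-1}(z',4)$ have $\mu_k$-measure greater than $\frac12m_{k-1}(z)$ and $\frac12m_{k-1}(z')$, respectively. Both lie in $B_k(z,6)\cap B_k(z',6)$, whose $\mu_k$-measure is at most $\min(m_{k-1}(z),m_{k-1}(z'))$. Hence the two balls meet. So $d_{k+i-1}(z,z')\le8$, and $d_k(z,z')\le2^{4-i}$.
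\end{proof}

\subsection{The diffeomorphisms, and summation along their trajectories}
For $z\in\calN_k$, let $H_z$ be the $\gamma_k$-symmetric endomorphism of $T_z\Sigma$ for which $e^{H_z}$ pulls $\gamma_{k+1}$ back to $\gamma_k$. Its norm is at most $C\sup_{[k,k+1]}|T(z,\cdot)|$.

Let $\varrho=\min(1,i_0)/8$. In $h_k$-normal coordinates $v$ centered at $z$, put $X_k=\zeta(|v|/\varrho)H_zv$, where $\zeta$ is a cutoff function equal to $1$ near $0$ and vanishing near $[1,\infty)$. Put $X_k=0$ outside the disjoint balls $B_k(z,\varrho)$. Fix a smooth $\theta:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$, and define
\[
\Psi_0=\mathrm{id},\qquad\Psi_r=\exp(\theta(r-k)X_k)\circ\Psi_k\quad(k\le r\le k+1).
\]
The $k$th step moves points by at most $\frac14$ in $d_k$. Since $d_{k+1}\ge2d_k$, this proves a).

Let $\varphi_k=\exp X_k$, and let $y\in K_k$. On $B_k(y,\frac12)$, the field $X_k$ and its first four derivatives are $O(\e_k(y))$. On $B_k(y,\frac14)$, so are $\varphi_k^*\gamma_{k+1}-\gamma_k$ and its first derivative, measured relative to $\gamma_k$ and on the scale of $h_k$. Both $X_k$ and $\varphi_k^*\gamma_{k+1}-\gamma_k$ vanish on $\calN_k$. Therefore
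\begin{equation}\label{step}
d_k(y,\varphi_k(y))\le C\e_k(y)D_k(y),\qquad
e^{-C\e_kD_k}\gamma_k\le\varphi_k^*\gamma_{k+1}\le e^{C\e_kD_k}\gamma_k\ \text{ at }y .
\end{equation}

Now fix integers $J<L$ and a point $y$ with $y_L\in K_L$. Abbreviate $\e_k=\e_k(y_k)$, and set
\[
\e^*=\max_{J\le k<L}\e_k,\qquad\sigma=\sum_{k=J}^{L-1}\e_kD_k(y_k).
\]
We claim that
\begin{equation}\label{sum}
\sigma\le C(\delta\e^*)^{1/2}.
\end{equation}

Choose $z\in K$ with $d_L(y_L,z)\le1$. For $k<L$ we have $d_k(y_k,z)\le1$, and by \eqref{step}
\[
D_k(y_k)\le D_k(z)+2^{k-L}+C\sum_{l=k}^{L-1}2^{k-l}\e_lD_l(y_l).
\]
Multiply by $\e_k\le C\eta$ and sum over $k$. The last term contributes at most $C\eta\sigma$, which is absorbed when $\eta$ is small. Thus
\[
\sigma\le2\e^*+2\sum_{k=J}^{L-1}\e_kD_k(z).
\]

Put $b_k=m_k(z)^{1/(2p)}$. This is a nonincreasing sequence with $b_{-1}\le C\delta^{1/2}$. By \eqref{epsm}, $\e_k\le C(\e^*)^{1/2}b_{k-1}$. For $i=i_k(z)$ we have $b_{k-1}\le C(b_{k-1}-b_{k+i})$, so Lemma \ref{net} gives
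\[
b_{k-1}D_k(z)\le C\sum_{i\ge0}2^{-i}(b_{k-1}-b_{k+i}).
\]
For each $i$ the sum over $k$ telescopes, and is at most $(i+1)b_{-1}$. Hence $\sum_k\e_kD_k(z)\le C(\delta\e^*)^{1/2}$. Since $\e^*\le C\delta$, this proves \eqref{sum}.

We have $\hg_{k+1}=\Psi_k^*\varphi_k^*\gamma_{k+1}$, so \eqref{step} and \eqref{sum} give \eqref{osc} for integer $r,r'$. An incomplete step changes $\hg$ by a factor $e^{O(\e)}$, so \eqref{osc} holds in general. In particular $\hg_r$ is uniformly equivalent to $\gamma_0$ on $\calD$, and $|\hg_r-\gamma_0|\le C\delta$. It follows also that $|B|\le C\e$, and b) is proved.

\subsection{The Sobolev estimates}
By the equivalence just proved, the pullback of $d\mu_{h_r}dr$ is comparable on $\calD$ to
\[
d\mu_\HH:=x^{-n-1}dx\,d\mu_{\gamma_0}=e^{nr}dr\,d\mu_{\gamma_0}.
\]
From \eqref{sob} and Fubini's theorem, $\e$ has norm at most $C\delta$ in $L^p(d\mu_\HH)$ and in $L^\infty$, hence also in $L^{2p}(d\mu_\HH)$. Put
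\[
E_m(y,r)=\int_0^re^{-m(r-s)}\e(y,s)\,ds,\qquad m=1,2 .
\]
These functions are well defined on $\calD$ by a), and are bounded by $C\delta$. Because $2p>n$, Young's inequality gives
\begin{equation}\label{young}
\|E_1\|_{L^{2p}(d\mu_\HH)}+\|E_2\|_{L^p(d\mu_\HH)}\le C\delta .
\end{equation}

Write $\del_r\hg=2\hg(\hat T\cdot,\cdot)$, so that $2\hg\hat T$ is the pullback of $2\gamma T+\mathcal L_{Y}\gamma$. Let $\hat\nabla$ be the connection of $\hg_r$. The tensors $\hat T$, $B$, $\hat\nu$ and their derivatives of order at most two with respect to $x\hat\nabla$ and $\del_r$ are all $O(\e)$.

Let $\Gamma$ be the difference of the connections of $\hg_r$ and $\gamma_0$. It vanishes at $r=0$, and $\del_r\Gamma$ is linear in $\hat\nabla\hat T$. So $|\del_r\Gamma|\le Cx^{-1}\e$, and $x|\Gamma|\le CE_1$. Next,
\[
\del_r\del_y\Gamma=\hat\nabla\del_r\Gamma+\Gamma*\del_r\Gamma=O(x^{-2}\e),
\]
so $x^2|\del_y\Gamma|\le CE_2$.

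Now $\del_y\hg=\Gamma*\hg$ and $x\del_x=-\del_r$. Converting $\hat\nabla$ into $\del_y$ in the bounds for $\hat T,B,\hat\nu$, we obtain
\[
x|\del w|\le C(\e+E_1),\qquad x^2|\del^2w|\le C(\e+E_2+E_1^2).
\]
Since $2p=n+1$, part c) follows from \eqref{young}. This proves Proposition \ref{gauge}. \hfill$\Box$

\subsection{Proposition \ref{gauge} implies boundary regularity}
\noindent{\it Proof of Theorem \ref{main}, a)$\Rightarrow$b):} Choose $r_0$ large, and write the metric on $\{r\ge r_0\}$ as
\[
g=ds^2+f(s)^2\gamma_s,\qquad s=r-r_0,\qquad f(s)=\frac{\sinh(r_0+s)}{\sinh r_0}.
\]
Then $\del_s\gamma_s=2\gamma_sT$, with $T$ as in Lemma \ref{riccati}. The metric $e^{2s}\gamma_s$ is a multiple of $g_{r_0+s}$, with a factor bounded above and below. By Lemmas \ref{bddgeom} and \ref{riccati}, the level sets have uniformly bounded geometry, and (H1), (H2) hold with $K=\Sigma$ and $\nu=0$.

Here $\calD=\Sigma\times[0,\infty)$ and $\e\to0$ uniformly. So by part b) of the proposition, $\hg$ and $B$ extend continuously to $x=0$, where $x=e^{-s}$. The function $xf$ is smooth and positive for $0\le x\le1$. By \eqref{pullback} and part c), $x^2F^*g$ is a metric of class $\calC^0\cap W^{2,p}$ on $\Sigma\times[0,1]$. Attaching this collar by $F$ defines $\overline M$. \hfill$\Box$

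\medskip
\noindent{\it Proof of Theorem \ref{small}, a):} The sectional curvatures lie in $[-n,0]$ and the injectivity radius is infinite. So \eqref{interior} holds everywhere with uniform constants. Use polar coordinates about any point, and put $\delta_0=\calE(g)^{1/p}$. By the Jacobi equation, $g_1-\sinh^2(1)\gamma_S$ is $O(\delta_0)$ in every $\calC^k$, and all $\nabla^kT$ are $O(\delta_0)$ on $\{r=1\}$. By \eqref{Tode}, $|T|\le C\delta_0$ for $r\ge1$. The preceding proof thus applies with $r_0=1$ and $\delta\le C\delta_0$. The estimate follows from part c) of the proposition and the trace theorem. \hfill$\Box$

\section{The converse: boundary regularity controls the energy}
We now prove that c) implies a) in Theorem \ref{main}. At the outset $x^2g$ is only continuous, and no rate of convergence at the boundary is known. The essential point is to obtain some rate. We do this with a system of equations whose nonlinear terms are all quadratic in quantities that vanish for a constant boundary metric.

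\subsection{Harmonic coordinates at infinity}
By Lemma \ref{blowup}, $g$ has bounded geometry and its curvature tends to $-1$. For a continuous function $f$, let $\mathsf Mf$ be its average against a smooth radial kernel for $g$, of small fixed radius. In the blow-ups of Lemma \ref{blowup}, uniform convergence of suitably rescaled $f$ implies smooth convergence of $\mathsf Mf$. In the limiting model, $\mathsf Mx$ is a constant multiple of $x$. So $\rho=\mathsf Mx$ is comparable to $x$, and near infinity
\[
\Delta\rho=(1-n+o(1))\rho,\qquad\nabla^2\rho^{-1}=(1+o(1))\rho^{-1}g .
\]

It follows that $g$ is convex at infinity. Indeed, for small $\rho_0$ the region $\{\rho\le\rho_0\}$ is negatively curved, and the outward normal geodesics from its boundary stay in it, by the convexity of $\rho^{-1}$. The normal exponential map is an expanding local diffeomorphism, with strictly convex level sets. It is therefore a covering, and it has one sheet because it is bijective over the boundary.

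It remains to bound the energy near each boundary point. Let $y^1,\dots,y^n$ be boundary coordinates there, extended to smooth functions on $\overline M$. Blowing up shows that $|\mathsf My^i-y^i|+|\Delta\mathsf My^i|\le Cx$. Solving a Dirichlet problem on an exhaustion of $\{\rho<\rho_0\}$, with $\rho$ as a barrier, we obtain functions $u^i$ with
\[
\Delta u^i=0,\qquad|u^i-y^i|\le Cx .
\]

At a boundary point $z$, the limiting model is
\[
x^{-2}\big(dx^2+\gamma_{ij}(z)\,d\tilde y^i\,d\tilde y^j\big),\qquad \tilde y^i=y^i+c^i(z)x .
\]
A blow-up limit of $u^i$ differs from $\tilde y^i$ by a harmonic function bounded by $Cx$. On a slab $\alpha<x<\beta$, the maximum principle bounds this difference by $C\alpha+C\beta(x/\beta)^n$. Letting $\alpha\to0$ and $\beta\to\infty$, we see that it vanishes. So the blow-ups of $u^i$ converge smoothly to $\tilde y^i$.

Put $G^{ij}=\langle du^i,du^j\rangle$ and $\xi=(\det G)^{1/(2n)}$. Then $x^{-2}G^{ij}\to\gamma^{ij}$ at the boundary, and every blow-up of the map $(\xi,u)$ converges smoothly to a linear isomorphism. Two points with the same image are a bounded distance apart, so this map is an injective local diffeomorphism near the boundary. It extends continuously by the identity on the boundary, so its image contains a half-box.

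We use $(\xi,u)$ as coordinates and rename them $(x,y)$. With $t=\log x$, write
\begin{equation}\label{metric}
g=N^2(dt-x^{-1}b_i\,dy^i)^2+x^{-2}a_{ij}\,dy^idy^j,\qquad N=1+\nu .
\end{equation}
Here the inverse matrix $a=(a^{ij})$ equals $x^{-2}G$, so $\det a=1$. Put $b^i=a^{ij}b_j$. Let $Z$ denote any of the fields $\del_t$, $x\del_{y^i}$, and set
\[
U=(Za,\nu,b).
\]
By the smooth convergence of the blow-ups, all $Z^\alpha U$ tend to zero uniformly as $x\to0$. The matrix $a$ extends continuously to $x=0$. Its boundary value $a_0$ is the normalized inverse of $\gamma$, and it lies locally in $\calX$, because $\calX$ is preserved by composition with smooth functions.

\subsection{The equations}
We write $Q$ for any finite sum of terms $Z^\alpha U\cdot Z^\beta U$, $|\alpha|,|\beta|\le2$, with coefficients depending smoothly on $a,U,ZU,Z^2U$. Let
\[
\calL=\del_t^2-n\del_t+x^2\del_i\,a^{ij}\del_j .
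\]
\begin{lemma}
The coefficients in \eqref{metric} satisfy
\begin{align}
\calL a&=Q,\label{eqa}\\
2(n-1)(\del_t-n)\nu&=x^2\del_i\del_ja^{ij}+Q,\label{eqnu}\\
(\del_t-n+1)b^i&=-xa^{ij}\del_j\nu-x\del_ja^{ij}+Q.\label{eqb}
\end{align}
\end{lemma}
\begin{proof}
In the coordinates $(t,y)$ we have $\sqrt{\det g}=Nx^{-n}$, $g^{ij}=x^2a^{ij}$, $g^{ti}=xb^i$ and $g^{tt}=N^{-2}+b^ib_i$. The equation $\Delta y^i=0$ is therefore
\[
(\del_t-n+1)(Nb^i)+x\del_j(Na^{ij})=0,
\]
which gives \eqref{eqb}. In the same way,
\begin{equation}\label{lapt}
\Delta t+n=-(\del_t-2n)\nu+x\del_jb^j+Q .
\end{equation}

Let $e_0=N^{-1}\del_t$, with dual form $e^0$. The Hessian of $y^i$ equals $e^0\otimes dy^i+dy^i\otimes e^0$ up to an error of size $x(|U|+|ZU|)$. Expanding about this value, we find
\[
\langle\nabla^2y^i,\nabla^2y^j\rangle=2e_0G^{ij}-2G^{ij}+x^2Q .
\]
Bochner's formula then gives $\Delta G=4e_0G-(2n+4)G+x^2Q$. Substituting $G=x^2a$, this becomes
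\[
\Delta a+2(\Delta t+n)a=Q .
\]
Since $\det a=1$, we have $a_{ij}\Delta a^{ij}=Q$. Hence $\Delta t+n=Q$ and $\Delta a=Q$. The latter is \eqref{eqa}.

Finally, we use the identity
\[
\dv(\nabla_{e_0}e_0)=e_0(\dv e_0)+\tr\big((\nabla e_0)^2\big)+\Ric(e_0,e_0).
\]
Here $\dv e_0=-n/N$ and $\tr((\nabla e_0)^2)=n(1-2\nu)+Q$, so the right side is $n(\del_t-2)\nu+Q$. The form dual to $\nabla_{e_0}e_0$ is $\iota_{e_0}de^0=x^{-1}\alpha_i\,dy^i$, where $\alpha_i=-x\del_i\nu-(\del_t-1)b_i+Q$. By \eqref{eqb}, $\alpha^i=x\del_ja^{ij}-(n-2)b^i+Q$. Thus
\[
n(\del_t-2)\nu=x^2\del_i\del_ja^{ij}-(n-2)x\del_ib^i+Q .
\]
By \eqref{lapt}, $x\del_ib^i=(\del_t-2n)\nu+Q$, and \eqref{eqnu} follows.
\end{proof}

\subsection{Two weighted inequalities}
Extend $a_0$ to $\RR^n$ by a cutoff. Let $\tilde a=a_0*\phi_x$, where $\phi$ is an even mollifier and $\phi_x=x^{-n}\phi(\cdot/x)$. Write $L^q_\HH$ for $L^q(x^{-n}dt\,dy)$ on bounded half-boxes, and note that $x\in L^{2p}_\HH$.

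The kernels which produce $\del_t\tilde a$ and $x^2\del^2\tilde a$ have vanishing moments of orders zero and one. Those which produce $Z\tilde a$ have mean zero. We also have $W^{n/p,p}=B^{n/p}_{p,p}\subset B^{n/2p}_{2p,2p}$. The description of Besov spaces by local means \cite{Tr} therefore gives
\begin{equation}\label{data}
Z\tilde a\in L^{2p}_\HH,\qquad \del_t\tilde a,\ x^2\del^2\tilde a\in L^p_\HH,
\end{equation}
and the same for all their $Z$-derivatives. All of these are also bounded.

Fix a small $\e>0$. After a linear change of $y$ and a dilation, we may assume that on $\{x<2,\ |y|<2\}$ the matrix $a$ is close to the identity, $|a-\tilde a|\le\e$, and $|Z^\alpha U|\le\e$ for $|\alpha|\le30$. Let $\chi$ be a cutoff function, smooth up to $x=0$, supported in $\{x<1,|y|<1\}$ and equal to $1$ near the origin. Then $Z^\alpha\chi=O(x)$ for $\alpha\ne0$. Put
\[
v=\chi\,(a-\tilde a).
\]

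Let $[f]_k(x,y)$ be the supremum of $|Z^\alpha f|$, $|\alpha|\le k$, over the box $|t'-t|\le\frac1{10}$, $|y'-y|\le\frac x{10}$. For $s\ge2$ and a Lipschitz weight $\omega(t)>0$ with $-n\le(\log\omega)'\le1$, set
\[
\|f\|=\Big(\int|f|^s\omega\,dt\,dy\Big)^{1/s},\qquad\|f\|_{(k)}=\|\,[f]_k\|.
\]
Changing the size of the boxes changes these norms by bounded factors. Let $f_0$ denote $x+[Z\tilde a]_l$ on a neighbourhood of the support of $\chi$, where $l$ is as large as needed. It is bounded and lies in $L^{2p}_\HH$.

\begin{lemma}\label{slave}
If $\e$ is small and $\|\chi U\|_{(0)}<\infty$, then for every $k$
\[
\|\chi U\|_{(k)}\le C_k\big(\min(\|v\|,\|Zv\|)+\|f_0\|\big),
\]
with constants independent of $\omega$.
\end{lemma}
\begin{proof}
Suppose $|\alpha|+|\beta|\le m$. On a box, interpolation gives $|Z^\alpha U||Z^\beta U|\le C[U]_m[U]_0$. Hence $[\chi Q]_k\le C_k([\chi U]_0+x)$ for all $k$, and for $k\le10$ the first term carries an extra factor $\e$.

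By \eqref{eqa}, $\calL v=\chi Q+O(f_0)$, and the same holds after differentiation. Apply the interior elliptic estimates to $v$, or to $v$ minus its mean over a box. They give
\[
\|\chi Za\|_{(6)}\le C\big(\min(\|v\|,\|Zv\|)+\e\|\chi U\|_{(0)}+\|f_0\|\big).
\]

If $f$ vanishes for $x\ge1$ and $(\del_t-m)f=f_1$, then
\begin{equation}\label{odesol}
f(x,y)=-\int_x^1(x/x')^mf_1(x',y)\,\frac{dx'}{x'} .
\end{equation}
For $m\ge n-1$ we have $sm>n$, so Young's inequality gives $\|f\|_{(0)}\le C\|f_1\|_{(0)}$. The same holds for derivatives, since $\del_t$ commutes with the equation and applying $x\del_y$ increases $m$ by one. Apply this to $\chi\nu$ using \eqref{eqnu}, and then to $\chi b$ using \eqref{eqb}. We obtain the bound displayed above for $\|\chi U\|_{(4)}$, and the term containing $\e$ can be absorbed. For larger $k$, repeat the argument using the bound already found for $\|\chi U\|_{(0)}$.
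\end{proof}

The second inequality is an energy estimate. We have
\[
\calL(|v|^s/s)\ge|v|^{s-2}\langle v,\calL v\rangle+c|v|^{s-2}|Zv|^2 .
\]
If $\|v\|$ and $\|Zv\|$ are finite, the boundary terms in an integration by parts tend to zero along a sequence $t\to-\infty$. Thus
\begin{equation}\label{energy}
c\int|v|^{s-2}|Zv|^2\omega\le\int|v|^{s-1}|\calL v|\,\omega+\frac1s\int|v|^s(\omega''+n\omega'),
\end{equation}
where all integrals are with respect to $dt\,dy$.

\subsection{From continuity to finite energy}
\noindent{\bf An initial rate:} Take $s=2$. For $0<\alpha<\beta<1$ let
\[
\omega=\max(x,\beta)^{-1/2}\min(1,x/\alpha).
\]
All the norms are then finite. The distribution $\omega''+n\omega'$ is nonpositive for $x\ge\alpha$, including at the two corners, and equals $(n+1)\omega$ for $x<\alpha$. So the last term in \eqref{energy} is at most $C\beta^{-1/2}\sup_{x<\alpha}|v|^2$. This tends to zero with $\alpha$, because $v$ is continuous and vanishes at $x=0$.

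Next, $|v|\le\e\chi$ and $|Q|\le C[U]_2^2$. Also $f_0$ and $f_0^2$ are integrable against $x^{-1/2}dt\,dy$, by H\"older's inequality, since $n/(2p)>\frac12$. Using Lemma \ref{slave} we get
\[
\int|v||\calL v|\,\omega\le C\e\|\chi U\|_{(2)}^2+C\le C\e\|Zv\|^2+C .
\]
Absorb the first term in \eqref{energy}, let $\alpha\to0$, and then let $\beta\to0$. This shows that $Zv$ and $[\chi U]_2$ lie in $L^2(x^{-1/2}dt\,dy)$. So does $v$, by Hardy's inequality. These functions are bounded, so they lie in $L^s(x^{-1/2}dt\,dy)$ for all $s\ge2$.

\medskip
\noindent{\bf The critical rate:} Now take $\omega=x^{-1/2}\max(x,\beta)^{1/2-n}$, which increases to $x^{-n}$ as $\beta\to0$. All norms are finite by the previous step. We have $\omega''+n\omega'\le0$ and $\omega'\le-\omega/2$. The second property gives the Hardy inequality $\int f^2\omega\le16\int(\del_tf)^2\omega$. Applying it to $f=|v|^{s/2}$ and using \eqref{energy}, we obtain
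\begin{equation}\label{coercive}
\|v\|\le C\|\calL v\| .
\end{equation}
For $s=2p$, Lemma \ref{slave} gives
\[
\|\calL v\|\le C\e\|\chi U\|_{(0)}+C\|f_0\|\le C\e\|v\|+C\|f_0\|,
\]
and $\|f_0\|$ is bounded independently of $\beta$. Hence $v$, $\chi U$ and all their $Z$-derivatives lie in $L^{2p}_\HH$.

\medskip
\noindent{\bf Second derivatives:} Replace $\chi$ by a cutoff supported where the old one equals $1$. Now $\chi Q\in L^p_\HH$. So is $\chi\calL\tilde a$, by \eqref{data}. The commutator $[\calL,\chi](a-\tilde a)$ is $O(x)$ times a function in $L^{2p}_\HH$, so it also lies in $L^p_\HH$. The same is true of all their $Z$-derivatives. By \eqref{coercive} with $s=p$ and elliptic regularity, $v$ and its $Z$-derivatives lie in $L^p_\HH$. Therefore, near the origin, $x^2\del^2a$ and its $Z$-derivatives lie in $L^p_\HH$.

By \eqref{eqnu} and \eqref{odesol}, $\nu$ and its $Z$-derivatives lie in $L^p_\HH$ near the origin. Now apply $x^2\del^2$ to \eqref{eqb}, after multiplying by a cutoff. On the left, this increases the constant $n-1$ by the number of $y$-derivatives. On the right, every term lies in $L^p_\HH$. So $x^2\del^2b\in L^p_\HH$ too.

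We have shown that the continuous metric $x^2g=N^2(dx-b_i\,dy^i)^2+a_{ij}\,dy^idy^j$ has first derivatives in $L^{2p}(dx\,dy)$ and second derivatives in $L^p(dx\,dy)$ near the origin. Its curvature is therefore in $L^p$. By conformal invariance and the compactness of $\del M$, $\calE(g)<\infty$. This completes the proof of Theorem \ref{main}. \hfill$\Box$

\section{Sequences with bounded energy: convergence and bubbling}
In this section $n=3$. In general there is no convex foliation with uniform bounds, since topology may concentrate arbitrarily close to the boundary. We use the level sets of the Yamabe defining function instead. The Obata-type computation below has been used for this compactification by Gursky and Han \cite{GH} and by Chen, Lai and Wang \cite{CLW}.

\subsection{The Yamabe defining function is almost a Busemann function}
Let $g$ satisfy \eqref{class}, and let $\barg=\rho^2g$ be a Yamabe compactification with $\max\rho=1$. With respect to $g$, define
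\[
u=-\log\rho,\quad\phi=1-|\nabla u|^2,\quad A=\nabla^2u-(|\nabla u|^2g-du\otimes du),\quad\be=|W|+|A|+|\phi| .
\]

\begin{proposition}\label{busemann}
The scalar curvature of $\barg$ satisfies $|\bar R|\le12$. Moreover $|\nabla u|^2\le2$ and $\int_M\be^2\,d\mu\le C(\Lambda)$. There is an $\e_1(\Lambda)>0$ such that if $\|\be\|_{L^2(B(q,1))}\le\e_1$, then on $B(q,\frac14)$ the metric $g$ has bounded geometry, all derivatives of $\nabla u$ are bounded, and
\begin{equation}\label{ereg}
|\nabla^k(W,A,\phi)|\le C_k\|\be\|_{L^2(B(q,1))}.
\end{equation}
\end{proposition}
\begin{proof}
We first compute with respect to $\barg$. Let $E$ be its trace-free Ricci tensor. The boundary is totally geodesic, so
\[
8\pi^2\chi(M)=\int\Big(\frac14|W|^2-\frac12|E|^2+\frac1{24}\bar R^2\Big)d\bar\mu .
\]
Since $\int\bar R^2\,d\bar\mu=\calY(g)^2$, both $\bar R$ and $E$ are bounded in $L^2(\barg)$ in terms of $\Lambda$.

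Put $c=\frac14\bar\Delta\rho+\frac1{12}\bar R\rho$. The Einstein equation and the conformal change formulas give
\begin{equation}\label{ids}
A=-\frac{\bar\nabla^2\rho}\rho=\frac12E-\Big(\frac c\rho-\frac{\bar R}{12}\Big)\barg,\qquad
\phi=1-|\bar\nabla\rho|^2=\frac{\bar R\rho^2}{12}-2c\rho .
\end{equation}
Since $\bar R$ is constant, $\dv E=0$. Taking the divergence of $\bar\nabla^2\rho$, and then one more divergence, we find
\begin{equation}\label{obata}
dc=-\tfrac12E(\bar\nabla\rho,\cdot),\qquad\bar\Delta c=\tfrac14\rho|E|^2 .
\end{equation}

On the boundary, $\bar\nabla^2\rho$ is pure trace and its tangential part vanishes, so $c=0$ there. By the maximum principle $c\le0$, and hence $\bar R\rho^2/12\le\phi\le1$. At a maximum point of $\rho$ we have $\rho=\phi=1$ and $\bar\Delta\rho\le0$, which gives $\bar R\ge-12$. Thus $|\bar R|\le12$, $|\bar\nabla\rho|^2\le2$ and $|c\rho|\le1$.

Next, integrate $\dv(c^2\rho^{-1}\bar\nabla\rho)$. There is no boundary term, and
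\[
|\bar\nabla\rho|^2-\rho\bar\Delta\rho=1+\phi+\tfrac16\bar R\rho^2\ge1-\tfrac14|\bar R|\rho^2 .
\]
Using \eqref{obata} and $c^2\le|c|/\rho$, we obtain
\[
\int\frac{c^2}{\rho^2}\,d\bar\mu\le\int\frac{|c|}\rho\Big(\frac14|\bar R|+2|E|\Big)d\bar\mu .
\]
So $c/\rho$ is bounded in $L^2(\barg)$. By \eqref{ids}, so are $A$ and $\phi/\rho^2$. In four dimensions this says exactly that $A$ and $\phi$ are bounded in $L^2(g)$.

Now compute with respect to $g$. If the energy in $B(q,1)$ is small, the volume lower bound and the $\e$-regularity theorem for Einstein metrics \cite{An1,BKN} give bounded geometry on $B(q,\frac12)$. Put $\kappa=\bar R\rho^2$. By \eqref{ids}, $\kappa=6\tr A-12\phi$ and
\[
\Delta u=2+|\nabla u|^2+\tfrac16\bar Re^{-2u}.
\]
Since $\nabla u$ and $\kappa$ are bounded, all derivatives of $\nabla u$ are bounded.

Let $P=\nabla^2e^u-e^ug=e^u(A-\phi g)$. The Ricci identity shows that $\nabla_aP_{bc}-\nabla_bP_{ac}$ is a contraction of $W$ with $\nabla e^u$, and that $\dv P=d\tr P$. We also have
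\[
\tr P=e^u(\kappa/6-2\phi),\qquad d\phi=-2A(\nabla u,\cdot),\qquad d\kappa=-2\kappa\,du .
\]
Together with the Bianchi equations for $W$, these form a homogeneous, overdetermined elliptic system for $(W,A,\phi)$, whose coefficients have bounded derivatives. This gives \eqref{ereg}.
\end{proof}

Decrease $\e_1$ so that the bounds \eqref{ereg} of the orders used below are small. Call $q$ {\it good} if $\|\be\|_{L^2(B(q,1))}\le\e_1$. Take a maximal set of points which are not good and are at mutual distances at least $2$, and call them the {\it centers}. Their number is at most $C(\Lambda)$. Every point at distance at least $2$ from all the centers is good.

In the good region we use the flow of $\nabla u/|\nabla u|^2$. In the resulting coordinates,
\begin{equation}\label{flow}
g=N^2du^2+g_u,\qquad N=(1-\phi)^{-1/2},\qquad\del_ug_u=2\big(g_u+N^2A\big),
\end{equation}
where $A$ is restricted to the level sets. In particular the flow expands the level sets by a factor of at least $2$ in unit time.

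\subsection{Convergence away from finitely many points}
We now prove parts a) and b) of Theorem \ref{compact}. We pass to subsequences without further comment.

\medskip
\noindent{\bf The interior:} We may assume that the number of centers is constant, and that along each sequence of centers $u_j$ either stays bounded or tends to infinity. Call these centers {\it inner} and {\it outer}. The minimum point of $u_j$ is not good, so there is an inner center.

The backward flow from a point of $\{u_j\le R'\}$ must leave the good region within time $R'$. So, for large $j$, this set lies within a bounded distance of the inner centers. By the orbifold compactness theorem \cite{An1,BKN}, the manifolds pointed at the inner centers converge to complete Einstein orbifolds, smoothly away from finitely many orbifold points. Let $M_\infty$ be the disjoint union of these limits, where centers at bounded distance from one another are counted once. The functions $u_j$ converge to a proper function $u_\infty$, and $\calE(g_\infty)\le\Lambda$.

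Fix $R$ so that the inner centers are at distance more than $200$ from $\{u_j\ge R\}$. The level sets $\{u_j=R\}$ converge smoothly to a closed manifold $\Sigma$, and we identify them with it. The flow identifies $\{u_\infty\ge R\}$ with $\Sigma\times[0,\infty)$. In these flow coordinates, with $r=u_j-R$, the metrics $g_j$ converge smoothly to $g_\infty$ on compact sets.

\medskip
\noindent{\bf The shadows of the outer centers:} Let $K^j\subset\Sigma$ be the compact set of points whose forward flow lines stay at distance at least $100$ from all centers. We claim that $\Sigma\setminus K^j$ is covered by a bounded number of sets whose diameters tend to zero.

For $y\notin K^j$, let $q(y)$ be the first point on its flow line at distance $100$ from a center. That center is outer, so $u_j(q(y))\to\infty$ uniformly. By volume comparison, the points $q(y)$ are covered by boundedly many balls of any fixed small radius. Suppose $q(y)$ and $q(y')$ lie in the same ball. After sliding $q(y')$ a short way along its flow line, we can join it to $q(y)$ by a path of length at most $1$ in a level set. Under the backward flow this path contracts, so it stays near the flow line of $y$ and remains in the good region. Its length tends to zero by the time it reaches $\Sigma$. This proves the claim. We may therefore assume that $\Sigma\setminus K^j$ accumulates only on a finite set $\calF_0$.

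\medskip
\noindent{\bf Coordinates at infinity:} Let $\calU_r$ be the set of points of $\Sigma$ whose flow lines stay at distance more than $3$ from the centers up to time $r$. Put $\gamma_r=e^{-2r}g_{R+r}$ and $\nu=N-1$, so that $T=N^2A$ by \eqref{flow}. Distinct flow lines are disjoint, so Proposition \ref{busemann} gives (H2).

A path of length at most $10$ in a level set, starting on a flow line from $K^j$, stays within distance $10$ of that line under the backward flow. It also stays in the good region under the forward flow for unit time. This gives (H1) for $K=K^j$.

Proposition \ref{gauge} now provides $\Psi^j_r$, $\calD_j$ and $\e_j$, with uniform constants. Let $\iota_j$ be the composition of $F_j$ with the flow map, and join it along $\Sigma$ to the embeddings given by the interior convergence. With $x=e^{-r}$ we have $\rho_j\circ\iota_j=e^{-R}x$.

For each fixed $k$ and large $j$, every point of $\Sigma$ is close to $K^j$. Hence $\calD_j\supset\Sigma\times[0,k]$. The nets $\calN_k$ have bounded cardinality, so we may assume that they converge, and that $\Psi^j_r\to\Psi^\infty_r$ smoothly for bounded $r$. We define $\overline M_\infty$ by using $\Psi^\infty$ to attach the collar $\Sigma\times[0,1]$, and put $\barg_\infty=e^{-2u_\infty}g_\infty$.

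The estimates of Proposition \ref{gauge} pass to the limit on the whole collar. By \eqref{ereg},
\[
\limsup_j\e_j(y,r)\le C\|\be_\infty\|_{L^2(\{u_\infty\ge R+r-C\})},
\]
which tends to zero as $r\to\infty$. So by \eqref{osc}, $\barg_\infty$ is continuous up to the boundary. It is of class $H^2$ by part c) of the proposition.

Next consider a point $y$ for which $\{y\}\times[0,\infty)$ is not contained in $\calD_j$. Fix $k$. If $j$ is large, then $\Psi^j_L(y)\notin K^j$ for some $L>k$. By part a) of the proposition, $\Psi^j_k(y)\in B_k(\calF_0,1)$. By \eqref{osc}, the preimage under $\Psi_k^j$ of each of these balls has diameter at most $Ce^{-k}$. Since $k$ is arbitrary, we may assume that such points $y$ accumulate only on a finite set $\calF_1\subset\Sigma$. Let $\calF$ be the union of $\calF_1$ and the orbifold points.

For large $j$, $\calD_j$ contains the part of any given compact $\Omega\subset\overline M_\infty\setminus\calF$ which lies in $\Sigma\times(0,1]$. There $\iota_j^*\barg_j$ extends continuously to $x=0$, is uniformly equivalent to $dx^2+\gamma_0$, and is bounded in $H^2$. The map $\iota_j$ is therefore Lipschitz, and extends to the boundary. The extension is injective, because a path leaving the image of a neighbourhood of a boundary point has $\barg_j$-length bounded below. Weak convergence in $H^2$ follows from the smooth interior convergence. This proves a).

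\medskip
\noindent{\bf Nothing else is lost:} Let $\Omega$ be the complement of the $\delta$-neighbourhoods of the orbifold points and of the sets $\{|y-z|<\delta,\ x<\delta\}$, $z\in\calF_1$. For large $j$, the points of $\{u_j\le R-\log\delta\}$ outside $\iota_j(\Omega)$ lie in boundedly many balls of $\barg_j$-radius $C\delta$, by the interior convergence.

Take any other point $q\in M_j\setminus\iota_j(\Omega)$. Follow the flow backward from $q$ until it comes within distance $100$ of an outer center or reaches the level $x=\delta$. This path has $\barg_j$-length at most $C\delta$. In the first case, $q$ is within $\barg_j$-distance $C\delta$ of that center. In the second, the path ends at some point $\iota_j(y,\delta)$. In our coordinates the flow lines are the integral curves of $\del_x-B$, and $B$ is bounded. So $y$ is within $C\delta$ of $\calF_1$, since otherwise the forward flow line would remain in $\iota_j(\Omega)$. This proves b).

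\subsection{Loss of uniform convergence implies bubbling}
Let $\calB$ be the set of $z\in\Sigma\setminus\calF$ for which there are $q_j\to z$ with $\limsup|W_j|(q_j)>0$. By Lemma \ref{blowup}, the convergence described in part c) of Theorem \ref{compact} fails at every point of $\calB$.

Consider any $z\in\Sigma\setminus\calF$ and any interior points $q_j\to z$. Balls of fixed radius about $q_j$ are eventually good, and the metrics on them are uniformly equivalent to $x^{-2}(dx^2+\gamma_0)$. So a subsequence converges smoothly to a complete, negatively curved Einstein manifold $(M',g')$ which is bi-Lipschitz to $\HH^4$. The functions $u_j-u_j(q_j)$ converge to a function $u$, and $\rho=e^{-u}$ corresponds to the height function of the upper half-space. Since $|\bar R_j|\le12$ and $\rho_j(q_j)\to0$, the metric $\barg'=\rho^2g'$ is scalar-flat. The identities \eqref{ids} and \eqref{obata} persist, and $\be\in L^2(g')$.

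\begin{lemma}\label{nontrivial}
If $W$ vanishes identically on $M'$, then so does $\be$.
\end{lemma}
\begin{proof}
Let $\mathbf n$ be the $\barg'$-unit vector field in the direction of $\bar\nabla\rho$. Chern's transgression formula writes the Gauss--Bonnet form of $\barg'$ as $d\Theta$, where $\Theta$ is a combination of $\overline{\Rm}\wedge\bar\nabla\mathbf n$ and $(\bar\nabla\mathbf n)^3$. By \eqref{ids}, the forms $\overline{\Rm}$ and $\bar\nabla\mathbf n$ have $g'$-norm at most $C\be$. So $\Theta$ and $d\Theta$ are integrable on the complete manifold $(M',g')$, and $\int d\Theta=0$ by Gaffney's theorem \cite{Ga}. Since $\bar R=0$, this says that
\[
\int|W|^2\,d\bar\mu=2\int|E|^2\,d\bar\mu .
\]
If $W=0$, then $E=0$, and $c$ is constant by \eqref{obata}. But $\phi=-2c\rho$ lies in $L^2(g')$ and $\rho$ does not. Hence $c=0$, and $\phi=A=0$ by \eqref{ids}.
\end{proof}

Now let $z\notin\calB$. Every limit $M'$ obtained at $z$ has $W=0$, hence $\be=0$. By \eqref{ereg}, $\e_j(q_j)\to0$ for all $q_j\to z$. So, given $\theta>0$, there is a neighbourhood of $z$ on which $\e_j\le\theta$ for all large $j$. By part b) of Proposition \ref{gauge}, there is an $x_1>0$ such that, for $y$ near $z$ and $0\le x\le x_1$,
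\[
|\iota_j^*\barg_j(y,x)-\iota_j^*\barg_j(y,x_1)|\le C\theta^{1/2}.
\]
The same bound holds for $\barg_\infty$, and the convergence at the level $x_1$ is smooth. Therefore $\iota_j^*\barg_j(q_j)\to\barg_\infty(z)$ whenever $q_j\to z$.

Finally, we may assume from the start that $\calE(g_j)$ converges, and that the measures $\iota_j^*(|W_j|^2d\mu_j)$ converge weakly on $\overline M_\infty\setminus\calF$. In the interior the limit is $|W_\infty|^2d\mu_\infty$. Each $z\in\calB$ gives a limit $(M_z,g_z)$ of positive energy, and this energy is at most the mass of the limit measure at $z$. So $\calB$ is countable and the energy inequality holds. The proof of Theorem \ref{compact} is complete. \hfill$\Box$

\section{Examples}
We finish by showing that the regularity class $\calX$ is fully realized, and that the exceptional set $\calF$ cannot be omitted.

\medskip
\noindent{\it Proof of Theorem \ref{small}, b):} We follow the method of Graham and Lee \cite{GL}. Write the hyperbolic metric as
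\[
g_0=x^{-2}\big(dx^2+(1-x^2/4)^2\gamma_S\big),
\]
and put $\delta=\|\gamma-\gamma_S\|_\calX$. Using a partition of unity, mollify $\gamma-\gamma_S$ at scale $x$ with an even kernel, and cut off the result near $x=1$. Call this tensor $\psi$. Let $\tilde g$ be obtained from $g_0$ by replacing $\gamma_S$ with $\gamma_S+\psi$.

Then $\tilde g-g_0$ and its $g_0$-covariant derivatives are $O(\delta)$. By the conformal change formula, the curvature of $\tilde g$ differs from constant curvature $-1$ by terms which are linear in $x\del_x\psi$, $x^2\del^2\psi$, $x^2\del\psi$ and $x^2\psi$, or quadratic in $x\del\psi$. As in \eqref{data}, this difference has norm at most $C\delta$ in $W^{6,p}(\HH^{n+1})$.

Consider the Einstein equation for $g=\tilde g+h$, in the DeTurck gauge relative to $\tilde g$, as a map from $W^{8,p}$ to $W^{6,p}$. Its linearization at $h=0$ differs by $O(\delta)$ from $\frac12(\Delta_L+2n)$, where $\Delta_L$ is the Lichnerowicz Laplacian of $g_0$. This operator is an isomorphism between these spaces \cite[Theorem C and Chapter 5]{Le}. The contraction mapping theorem gives a solution with $\|h\|_{W^{8,p}}\le C\delta$.

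In particular $h$ and its first two derivatives are small and tend to zero at infinity. So $g$ is negatively curved and has conformal infinity $[\gamma]$, and $\|W\|_{L^p}\le C\delta$. The gauge one-form tends to zero at infinity, and by the Bianchi identity it is annihilated by $\nabla^*\nabla-\Ric$. It vanishes by the maximum principle, so $g$ is Einstein. \hfill$\Box$

\begin{corollary}
Every germ of a metric of class $\calX$ occurs in the conformal infinity of a complete Einstein manifold of arbitrarily small energy.
\end{corollary}
\begin{proof}
Choose coordinates in which $\gamma(0)$ is the identity matrix $I$. The top order seminorm of $\calX$ is scale invariant, and $\gamma$ is continuous. So $\gamma(\lambda y)-I$ tends to zero in $\calX$ on the unit ball as $\lambda\to0$. Cut it off, transfer it to $S^n$ by stereographic projection, and apply part b) of Theorem \ref{small}.
\end{proof}

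Finally, let $M_j=\HH^4/\mathbb Z$, where the generator translates along a geodesic by a distance $\ell_j\to\infty$. Here $W=0$ and $\chi=0$. The conformal infinity $S^1\times S^2$ has positive Yamabe constant, and the injectivity radius tends to infinity. So \eqref{class} holds, and each component of $M_\infty$ is $\HH^4$. Since $\overline M_j=S^1\times\overline{B}{}^3$ is not a ball, $\calF$ must contain boundary points. Topology can thus be lost at $\calF$ even when no Weyl energy is lost.

\end{document}
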